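\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathcal O}
\newcommand{\GG}{\mathcal G}
\newcommand{\XX}{\mathcal X}
\newcommand{\m}{\mathfrak m}
\newcommand{\g}{\mathfrak g}
\newcommand{\stmt}[2]{\medskip\noindent{\bf #1 } {\em #2}\medskip}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\eop}{\hfill$\Box$\medskip}

\begin{document}
\title{Lifting totally geodesic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Lefschetz hyperplane theorem for the fundamental group of an arithmetic hyperbolic manifold of simplest type and dimension at least four: in any proper quotient, all but finitely many totally geodesic hypersurfaces carry the image of a fixed congruence subgroup.
\end{abstract}

\section{Introduction}

Let $M=\mathbb H^n/\Gamma$ be a hyperbolic manifold of finite volume. A {\em hypersurface} in $M$ will mean a connected, immersed, totally geodesic submanifold $Y$ of codimension one and finite volume. An {\em elevation} of $Y$ to a cover of $M$ is a component of its pullback.

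When $M$ is arithmetic of simplest type it has infinitely many hypersurfaces, and these are often compared with the hyperplane sections of a projective variety \cite{B}, \cite{BHW}. By Lefschetz's theorem, a smooth hyperplane section of positive dimension carries the whole fundamental group. This cannot hold for $Y$, since $\pi_1(Y)$ has infinite index in $\Gamma$. The problem that remains is to decide how much of a given {\em proper quotient} of $\Gamma$ is carried by $\pi_1(Y)$. Equivalently, one asks how many elevations $Y$ has to a given regular cover.

Several neighboring questions have been answered. Lefschetz properties for cohomology with real coefficients are proved in \cite{B} and \cite{BC}. By \cite{BFMS} and \cite{BMSU}, an unbounded Zariski dense representation of $\Gamma$ into a suitably compatible simple group either extends to the ambient Lie group or remains Zariski dense on all but finitely many hypersurfaces. In dimension three, Lafont, Rao and Sun \cite{LRS} recently showed that every finite quotient is carried by some quasi-Fuchsian surface, built for that quotient.

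For totally geodesic $Y$ there is an obstruction: $\pi_1(Y)$ fixes a line, so it misses most of a typical congruence quotient. We know of no earlier result deciding whether this is the only obstruction, even for double covers. Equidistribution alone does not decide it, because each elevation to a finite cover equidistributes however many there are. We show that in dimension at least four there is no other obstruction, for finite or infinite quotients.

\stmt{Theorem 5.1.1}{Let $M=\mathbb H^n/\Gamma$ be arithmetic of simplest type, with $n\ge4$, and let $N$ be a nontrivial normal subgroup of $\Gamma$. There is a congruence subgroup $\Gamma^*\subset\Gamma$ such that
$$\Gamma^*\subset N\cdot\pi_1(Y)$$
for all but finitely many hypersurfaces $Y$, and for every choice of $\pi_1(Y)$ in its conjugacy class.}

The manifold may be closed or cusped, and $\Gamma$ need not be a congruence group. Taking $N$ to be a kernel gives

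\stmt{Corollary}{If $\varphi$ is a non-injective homomorphism from $\Gamma$ to any group, then for all but finitely many $Y$ the index of $\varphi(\pi_1(Y))$ in $\varphi(\Gamma)$ is finite, and bounded independently of $Y$. The index is $1$ if $\ker\varphi$ lies in no proper congruence subgroup.}

For finite covers, the count of elevations reduces to a count in a congruence cover.

\stmt{Theorem 4.4.1}{With $M$ as above, let $M'\to M$ be a finite cover, and let $M''\to M$ be the largest congruence cover through which it factors. All but finitely many hypersurfaces have the same number of elevations to $M'$ as to $M''$. If $M'\neq M''$, then only finitely many hypersurfaces lift to $M'$.}

The starting point is an idea of Leininger \cite{L}. To compress a totally geodesic surface in a Dehn filling, he multiplies conjugates of an element of the kernel so that the product preserves a plane, and he uses a congruence condition to place the conjugating element in the lattice. Here we arrange that a product of conjugates carries a hyperplane to a {\em prescribed} hyperplane, again finding the conjugating elements by congruences. We join the two hyperplanes through a third which crosses both. This device is due to Kneser \cite{K2}, who used it in higher rank to prove the congruence subgroup property for spin groups. That property fails in rank one, where only crossing hyperplanes have infinite common stabilizer. The work of this paper is to show that the crossings of a large hypersurface are plentiful enough, and to control the primes at which they degenerate.

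Section 2 fixes notation and states the results we quote. Section 3 concerns pairs and triples of vectors in a quadratic space. In Section 4 we take limits of hypersurfaces, and we end it by deducing Theorem 4.4.1 from Theorem 5.1.1. Section 5 contains the proof of Theorem 5.1.1 and some complements.

\section{Arithmetic hyperbolic manifolds}

Throughout, $n\ge4$. Let $k$ be a totally real field of degree $d$, with ring of integers $\OO$. Let $V$ be a $k$-vector space of dimension $n+1$ with a symmetric bilinear form $x\cdot y$, and put $q(x)=x\cdot x$. We assume that $q$ has signature $(n,1)$ at one real place $v_0$ and is positive definite at the others. Subscripts denote completions, and $\Nm$ is the absolute norm.

We view $\mathbb H^n$ as a sheet of $\{q=-1\}$ in $V_{v_0}$. The connected quadric $\mathcal S=\{q=1\}\subset V_{v_0}$ consists of the unit normals to hyperplanes. Two hyperplanes cross exactly when their unit normals satisfy $|\xi\cdot\eta|<1$.

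Fix an $\OO$-lattice $L\subset V$ with $L\cdot L\subset\OO$. For a nonzero ideal $I$, let $\Gamma(I)$ be the group of elements of $\SO(L)$ which preserve $\mathbb H^n$ and act trivially on $L/IL$. A lattice $\Gamma$ is {\em of simplest type} if it is commensurable with some such $\Gamma(\OO)$. A {\em congruence subgroup} of $\Gamma$ is a subgroup containing $\Gamma\cap\Gamma(I)$ for some $I$. Hypersurfaces correspond to $\Gamma$-orbits of lines $ka\subset V$ with $q(a)$ totally positive, and $\pi_1(Y)$ is the stabilizer of the line.

Let $\theta$ be the spinor norm, and let $\Omega(E)$ be its kernel on $\SO(E)$. The group $\theta(\Gamma(\OO))$ is finite, and each of its nontrivial elements is nontrivial at some prime. So we may fix $I_0$ such that
$$\Lambda=\Gamma(I_0)$$
is torsion free and lies in $\Omega(V)$. Let $K_p$ be the group of elements of $\Omega(V_p)\cap\SO(L_p)$ acting trivially on $L_p/I_0L_p$. Then $\Lambda$ consists of the elements of $\SO(V)$ that lie in every $K_p$. We call $p$ {\em good} if $p\nmid 6I_0$ and $L_p$ is unimodular. We write $\Lambda_a$ for the stabilizer of a vector $a$.

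Besides Witt's theorem, the Hasse--Minkowski theorem and Borel density, we use the following.

\stmt{Theorem 2.1}{{\rm (\cite[101:8, 104:4]{O}, \cite[Theorem 7.12]{PR})} Let $E\subset V$ be a nondegenerate subspace of dimension at least $3$ which is indefinite at $v_0$. Then $\theta(\SO(E))$ consists of all square classes that are positive at the real places other than $v_0$. Moreover $\Omega(E)$ is dense in the restricted product of the groups $\Omega(E_v)$, $v\ne v_0$.}

\stmt{Theorem 2.2}{Let $H\cong\SO_0(n-1,1)$ be the stabilizer in $\SO_0(n,1)$ of a point of $\mathcal S$.

{\rm (a) (Moore, see \cite{Z})} In a unitary representation of $\SO_0(n,1)$, every $H$-fixed vector is fixed by the whole group.

{\rm (b) (Mozes--Shah \cite{MS})} The closed $H$-orbits in $\Lambda\backslash\SO_0(n,1)$ associated with a sequence of distinct hypersurfaces equidistribute.}

\section{Quadratic forms}

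\subsection{Perturbing a Gram matrix}

A tuple in $L_p$ is {\em independent at $p$} if its reduction modulo $p$ is linearly independent.

\stmt{Lemma 3.1.1}{Let $u=(u_1,\dots,u_l)$ be linearly independent in $V_v$.

{\rm (a)} If $u_1',\dots,u_{l-1}'$ are close to $u_1,\dots,u_{l-1}$, and $c_j$ is close to $u_j\cdot u_l$ for $j\le l$, then there is $u_l'$ close to $u_l$ with $u_j'\cdot u_l'=c_j$ for $j\le l$.

{\rm (b)} Two tuples close to $u$ with the same Gram matrix differ by an element of $\Omega(V_v)$ close to $1$.

If $v=p$ is good and $u$ is independent at $p$, then ``close'' may be read as ``congruent modulo $p$''.}

\pf The map $w\mapsto(u_j\cdot w)_j$ is onto, so (a) follows from the implicit function theorem. The Gram map is likewise a submersion at $u$, and the kernel of its derivative is $\mathfrak{so}(V_v)u$. Choose a slice $T$ through $u$ on which the Gram map is a local isomorphism. Then $\Omega(V_v)\times T\to V_v^l$ is a submersion at $(1,u)$, which gives (b). In the last case the same linear algebra holds over the residue field, and we use Hensel's lemma.\eop

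\subsection{Good primes}

Let $p$ be good. We use Witt's theorem in its integral form \cite[\S4]{K3}: two tuples that are independent at $p$ and have the same Gram matrix differ by an element of $\mathrm O(L_p)$. A pair is {\em regular at $p$} if it is independent at $p$ and its Gram matrix is nonzero modulo $p$. A pair with unit Gram determinant is {\em unimodular}, and is in particular regular.

\stmt{Lemma 3.2.1}{The group $K_p$ is transitive on primitive vectors with a given value of $q$, and on regular pairs with a given Gram matrix.}

\pf Modulo $p$, the orthogonal complement of the vector or pair has dimension at least $3$ and radical of dimension at most $1$. So the complement in $L_p$ contains a unimodular plane. Reflections in that plane have every unit spinor norm. We use them to correct the determinant and spinor norm of the isometry given by Witt's theorem.\eop

For the rest of this subsection, vectors are primitive and have $q=D$. Write
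$$\Delta(t)=D^2-t^2$$
for the Gram determinant of a pair with inner product $t$. If $x\wedge y\neq0$, let $p^e$ be the exact power of $p$ dividing it, so that $y\equiv\lambda x \pmod{p^e}$ for some $\lambda$. When $e>0$, $\lambda$ is a unit and $\lambda^2D\equiv D\pmod p$. Hence in that case
\begin{equation}\label{eq:det}
t'\equiv\lambda t \pmod p\quad\Longrightarrow\quad\Delta(t')\equiv\lambda^2\Delta(t)\pmod p .
\end{equation}

\stmt{Lemma 3.2.2}{Let $s=x\cdot y$, and let $t,t'\in\OO_p$ satisfy $t'\equiv\lambda t\pmod{p^e}$. Suppose that one of $\Delta(s),\Delta(t),\Delta(t')$ is a unit. Then there is $z\in L_p$ with $q(z)=D$, $x\cdot z=t$ and $y\cdot z=t'$, such that $(x,z)$ and $(y,z)$ are independent at $p$.}

\pf The complement of a unimodular pair is unimodular of rank at least $3$, so it represents every element of $\OO_p$ primitively. A unimodular pair can therefore be extended to an independent triple with any prescribed last row in its Gram matrix. This settles the case in which $\Delta(s)$ is a unit.

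Otherwise we may assume that $\Delta(t)$ is a unit, by symmetry if $e=0$ and by (\ref{eq:det}) if $e>0$. Write $y=\lambda x+\pi^ew$, where $\pi$ is a uniformizer and $(x,w)$ is independent at $p$. Choose a pair $(x',z')$ in $L_p$ with $q(x')=q(z')=D$ and $x'\cdot z'=t$. Extend it to an independent triple by a vector $w'$ with
$$q(w')=q(w),\qquad x'\cdot w'=x\cdot w,\qquad z'\cdot w'=(t'-\lambda t)/\pi^e .$$
An isometry of $L_p$ takes $(x',w')$ to $(x,w)$. Let $z$ be the image of $z'$.\eop

\stmt{Lemma 3.2.3}{Let $(a,x)$ and $(a,y)$ be independent at $p$, with both Gram matrices zero modulo $p$. There is a unit $s_p$ such that for every $s\equiv s_p\pmod p$ some $z$ satisfies $(a,z)\in K_p(a,y)$ and $x\cdot z=s$.}

\pf Choose $w\in L_p$ with $a\cdot w=1$. The pair $(a,w)$ is unimodular. Let $L'$ be its complement. Modulo $p$, each of $x$ and $y$ is a multiple of $a$ plus a nonzero vector of $L'/pL'$. The group $K_p\cap\SO(L')$ acts irreducibly on $L'/pL'$, so it contains an element $\kappa$ for which $s_p=x\cdot\kappa y$ is a unit. The pair $(x,\kappa y)$ is unimodular and orthogonal to $a$ modulo $p$, so $(a,x,\kappa y)$ is independent at $p$. Now perturb $\kappa y$ by Lemma 3.1.1(a), and apply Lemma 3.1.1(b).\eop

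\subsection{From local to global}

\stmt{Lemma 3.3.1}{Let $u$ be a vector or a pair of vectors in $V$ whose Gram matrix is positive definite at every real place. If $u'$ is another such, and $u'\in K_pu$ for every $p$, then $u'\in\Lambda u$.}

\pf The complement $E$ of $u$ satisfies the hypothesis of Theorem 2.1. Witt's theorem gives $h\in\mathrm O(V)$ with $hu=u'$. After multiplying by an element of $\mathrm O(E)$, we may assume that $h\in\Omega(V)$. Write $u'=\kappa u$ with $\kappa\in\prod K_p$. Then $h^{-1}\kappa$ lies in the restricted product of the $\Omega(E_p)$. So it equals $\delta\kappa'$, with $\delta\in\Omega(E)$ and $\kappa'\in\prod K_p$. The element $h\delta=\kappa\kappa'^{-1}$ lies in $\Lambda$ and takes $u$ to $u'$.\eop

The sign condition at $v_0$ in the next lemma removes the spinor obstruction of \cite{K1}, which is present when $n=4$.

\stmt{Lemma 3.3.2}{Let $(x,y)$ be a pair as in Lemma 3.3.1. Let $T$ be a symmetric $3\times3$ matrix over $k$, of signature $(2,1)$ at $v_0$ and positive definite at the other real places. Suppose that for every $p$ some triple $(x,y,z_p)$ has Gram matrix $T$, with $z_p\in L_p$ for almost all $p$. Then there is $z\in V$ with $(x,y,z)\in K_p(x,y,z_p)$ for every $p$.}

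\pf Let $E$ be the complement of $(x,y)$. Finding a vector $z_0\in V$ such that $(x,y,z_0)$ has Gram matrix $T$ amounts to representing a nonzero number by $E$. This is possible at every place, hence over $k$. Choose $u_p\in\SO(E_p)$ with $u_pz_0=z_p$, preserving $L_p$ for almost all $p$.

The complement of $(x,y,z_0)$ is totally positive definite of dimension $n-2\ge2$. Choose a plane $P$ in it, and put $k'=k(\sqrt{-\det P})$, a totally imaginary field. The spinor norms of $\SO(P_p)$ are the local norms from $k'$.

The product of $k^\times$ with the norms of the ideles of $k'$ has index two in the ideles of $k$. It does not contain the idele which is $-1$ at $v_0$ and $1$ elsewhere. Extend $(\theta(u_p))_p$ to an idele by $1$ at the definite places and by a suitable sign at $v_0$. We obtain $\theta(u_p)=c\,\nu_p$, where the $\nu_p$ are local norms and $c\in k^\times$ is positive at the definite places.

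Choose $\rho\in\SO(E)$ with spinor norm $c$. Choose $\tau_p\in\SO(P_p)$ with spinor norm $\nu_p^{-1}$, preserving $L_p$ for almost all $p$. Then $u_p\tau_p\rho^{-1}$ lies in $\Omega(E_p)$ and takes $\rho z_0$ to $z_p$. By Theorem 2.1 it equals $\kappa_p\delta$, where $\kappa_p\in K_p$ fixes $x$ and $y$, and $\delta\in\Omega(E)$ does not depend on $p$. Take $z=\delta\rho z_0$.\eop

\section{Sequences of hypersurfaces}

In Sections 4.1--4.3, $N$ is a nontrivial normal subgroup of $\Lambda$. It is Zariski dense in $\SO(V)$.

\subsection{Elements in general position}

\stmt{Lemma 4.1.1}{For nonempty open sets $U,U'\subset\mathcal S$, the set $T=\{\delta\in\Lambda \mid \delta U\cap U'\neq\emptyset\}$ is Zariski dense in $\SO(V)$.}

\pf By Theorem 2.2(a), $T$ is not empty. Let $\delta\in T$. If $b\in V$ is a positive multiple of a point of $U\cap\delta^{-1}U'$, then $\delta\Lambda_b\subset T$, so the Zariski closure $\overline T$ contains $\delta\,\SO(b^\perp)$. Such $b$ are Zariski dense, so the same holds for every anisotropic $b$. Thus $\overline T$ is invariant under right multiplication by all the groups $\SO(b^\perp)$, and these generate $\SO(V)$.\eop

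Fix $m$ so large that $r=2m+4n$ satisfies $r(n+1)<\binom{m+n}{n}$.

\stmt{Lemma 4.1.2}{There are $g_1,\dots,g_r\in N$ and a nonempty open set $U\subset\mathcal S$ such that

{\rm (1)} $0<|\xi\cdot g_j\xi|<1$ for all $\xi\in U$ and all $j$;

{\rm (2)} each $g_j$ has $n+1$ distinct eigenvalues;

{\rm (3)} for $j\ne l$, no eigenvector $u\in V\otimes\bar k$ of $g_j$ satisfies $q(u)^2=(u\cdot g_lu)^2$;

{\rm (4)} $q$ and any $n$ of the forms $x\cdot g_jx$ have no common nonzero zero over $\bar k$.}

\pf Choose $g\in N$ with distinct eigenvalues. Since $g+g^{-1}$ is not scalar, $Q(x)=x\cdot gx$ is not a multiple of $q$. Take $o\in\mathbb H^n$, and take $\xi\in\mathcal S$ orthogonal to $o$ and $g^{-1}o$ which is not an eigenvector. The hyperplanes normal to $\xi$ and $g\xi$ cross at $o$. So $U_0=\{\xi\in\mathcal S\mid 0<|Q(\xi)|<1\}$ is nonempty.

For $u\ne0$, the $\SO(V\otimes\bar k)$-orbit of $u$ is dense in the irreducible quadric $\{q=q(u)\}$. It follows that $Q(\delta u)^2\ne q(u)^2$ for $\delta$ outside a proper subvariety.

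We choose $g_j=\delta_jg\delta_j^{-1}$ inductively, keeping $\bigcap_j\delta_jU_0$ nonempty, and let $U$ be this intersection. For (4), we require each new form not to vanish at one chosen point of each component of each projective variety cut out by $q$ and earlier forms. This and (3) exclude only finitely many proper subvarieties at each stage, so Lemma 4.1.1 supplies $\delta_j$.\eop

By the choice of $m$, some nonzero form $F$ of degree $m$ over $k$ vanishes on all the eigenlines of all the $g_j$. We scale $F$ to be integral on $L$. In coordinates diagonalizing $g_j$, the components of $x\wedge g_jx$ are nonzero multiples of the products of two distinct coordinates. They therefore generate the ideal of the eigenlines of $g_j$, and this ideal contains $F$. The form $F$ will bound the degenerations modulo large primes, in place of a sieve like that of \cite{E}.

Fix integral ideals representing the class group of $k$. Let $S$ be a finite set of primes containing their factors and all primes that are not good. Take $S$ so large that, for $p\notin S$, conditions (3) and (4) persist modulo $p$, and $F$ lies in each of the above ideals over $\OO_p$. From now on, {\em coprime} means having no common prime factor outside $S$.

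\subsection{Limits}

Let $\Sigma$ consist of $S$ and the real places, and put
$$K_S=\prod_{p\in S}K_p,\qquad \GG=\prod_{v\mid\infty}\Omega(V_v)\times K_S .$$
Given $a_i\in V$ with $D_i=q(a_i)$ totally positive, and $x\in\Lambda a_i$, define $\hat x\in\prod_{v\in\Sigma}V_v$ to be $x/\sqrt{D_i}$ at the real places and $x$ at the primes of $S$. For $t\in\OO$, similarly let $\hat t$ be $t/D_i$ at the real places and $t$ at the primes of $S$.

\stmt{Lemma 4.2.1}{Take a sequence of distinct hypersurfaces in $\mathbb H^n/\Lambda$. After passing to a subsequence, they are represented by vectors $a_i\in L$ such that

{\rm (1)} $a_i$ is primitive at every $p\notin S$, the ratios of the conjugates of $D_i$ are bounded, and $\Nm D_i\to\infty$;

{\rm (2)} $\hat a_i$ converges to a point $\alpha$, and $\Lambda\alpha$ is dense in $\XX=\GG\alpha$;

{\rm (3)} every component of $\alpha$ is nonzero and is an eigenvector of no $g_j$;

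{\rm (4)} at $v_0$ we have $\alpha\in U$ and $F(\alpha)\ne0$, and $\alpha,\gamma\alpha,\gamma^2\alpha$ are independent for every $\gamma\ne1$ in $\Lambda$.}

\pf Scale $a_i$ so that its content is one of the chosen ideals, and multiply by a unit to balance the conjugates of $D_i$. Along a subsequence, $a_i$ converges at the primes of $S$ to some $\beta$ with nonzero components. Fix a unit vector $e$ at each real place, and write $\hat a_i=h_i(e,a_i)$ with $h_i\in\prod_{v\mid\infty}\Omega(V_v)$.

Write $\GG=\SO_0(n,1)\times C$ with $C$ compact, and let $H$ be the stabilizer of $e_{v_0}$ in the first factor. The lattice $\Lambda\subset\GG$ projects densely to $C$ by Theorem 2.1. So $H$ acts ergodically on $\Lambda\backslash\GG$ by Theorem 2.2(a).

Let $Z\subset\Lambda\backslash\GG$ be the set of subsequential limits of sequences whose $i$th term lies in $\Lambda h_iH$. It is closed and $H$-invariant, and $ZC=\Lambda\backslash\GG$ by Theorem 2.2(b). If $C'$ is a compact neighborhood of $1$ in $C$, then finitely many right translates of $ZC'$ cover $\Lambda\backslash\GG$. Thus $ZC'$ is closed, $H$-invariant and of positive measure, so it is everything. Shrinking $C'$ gives $Z=\Lambda\backslash\GG$.

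For almost every $h\in\GG$, the set $\Lambda hH$ is dense in $\GG$. Put $\alpha=h(e,\beta)$. Apart from the open condition $\alpha\in U$, conditions (3) and (4) also hold for almost every $h$. Here we use that every $\gamma\neq1$ is loxodromic or parabolic, so that its minimal polynomial has degree at least $3$. Choose $h$ with all these properties. Since $\Lambda h\in Z$, suitable $\Lambda$-translates of a subsequence of the $a_i$ satisfy $\hat a_i\to\alpha$. Finally $\Nm D_i\to\infty$, for otherwise infinitely many $a_i$ would lie in a bounded subset of the discrete set $L\subset V\otimes_{\mathbb Q}\mathbb R$.\eop

We fix such a sequence, and often omit the index $i$. Implied constants are independent of $i$. For $x,y\in\Lambda a$ with $x\wedge y\neq0$, let $\m(x,y)$ be the largest divisor of $x\wedge y$ among ideals with no prime factor in $S$. There is $\lambda\in\OO$ with $y\equiv\lambda x$ modulo $\m(x,y)$.

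\stmt{Lemma 4.2.2}{Let $\m_i$ be ideals with no prime factor in $S$ and with $\Nm\,\m_i\ll(\Nm D_i)^{3/4}$. Let $c_i,B_i\in\OO$, with $0<\Nm B_i\ll(\Nm D_i)^{O(1)}$, and let $\tau\in\mathbb R^d\times\prod_{p\in S}\OO_p$. For large $i$ there are $t_i\equiv c_i\pmod{\m_i}$ such that $\hat t_i\to\tau$, and $\Delta(t_i)$ is a unit at every $p\notin S$ which divides $B_i$ but not $\m_i$.}

\pf It suffices to put $\hat t_i$ in a fixed neighborhood of $\tau$. This confines $t_i$ to a box with comparable sides and volume comparable to $\Nm D$, and to a residue class modulo a fixed ideal supported on $S$. The number of points of the box in a residue class modulo an ideal $\mathfrak a$ is the expected number, up to an error $O(1+(\Nm D/\Nm\,\mathfrak a)^{1-1/d})$.

Put $R=\Nm D/\Nm\,\m\gg(\Nm D)^{1/4}$, and let $\omega$ be the number of primes to be avoided. Each excludes at most two residue classes, and has norm at least $3$. By inclusion and exclusion, the number of solutions is at least
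$$c\,3^{-\omega}R-O(3^{\omega}R^{1-1/d})$$
for a constant $c>0$. These primes divide $B$, so $3^\omega=(\Nm D)^{o(1)}$, and the count is eventually positive.\eop

\subsection{Triangles}

Call $(\xi,\eta)\in\XX^2$ {\em admissible} if it is linearly independent at every place of $\Sigma$ and $0<|\xi\cdot\eta|<1$ at $v_0$. Call a triple {\em admissible} if it is linearly independent at every place of $\Sigma$, its three pairs are admissible, and its Gram determinant is negative at $v_0$. The three hyperplanes then cross in pairs but have no common point. Both conditions are open and $\GG$-invariant.

\stmt{Lemma 4.3.1}{If $(\xi,\eta)$ and $(\xi,\eta')$ are admissible, there is an admissible triple $(\xi,\eta,\zeta)$ with $(\xi,\zeta)\in\GG(\xi,\eta')$.}

\pf We work one place at a time, moving $\eta'$ by the stabilizer of $\xi$. At $v_0$, write $\xi\cdot\eta=\cos\phi$ and $\xi\cdot\eta'=\cos\phi'$. Then $\eta\cdot\zeta$ can be any real number, and the Gram determinant is negative when this number lies outside the closed interval with endpoints $\cos(\phi\pm\phi')$. As $\phi\ne\pi/2$, this interval is not all of $[-1,1]$, so a suitable value exists. At every other place the orbit of $\eta'$ has dimension $n-1\geq3$, by Lemma 3.1.1, so it is not contained in the span of $\xi$ and $\eta$.\eop

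A sequence of pairs $(x_i,y_i)$ in $\Lambda a_i$ has {\em shape} $(\xi,\eta)$ if $\hat x_i\cdot\hat y_i\to\xi\cdot\eta$, and there are $\kappa_i\in K_S$ with $\kappa_i(x_i,y_i)\to(\xi,\eta)$ at the primes of $S$. This depends only on the $\GG$-orbit of $(\xi,\eta)$. Lemmas 3.1.1(b) and 3.3.1 immediately give

\stmt{Lemma 4.3.2}{Suppose two sequences of pairs have the same admissible shape. Suppose that their $i$th terms have equal inner products and are $K_p$-equivalent for every $p\notin S$. Then the $i$th terms are $\Lambda$-equivalent for large $i$.}

\stmt{Lemma 4.3.3}{Let $(\xi,\eta,\zeta)$ be admissible, and let $(x_i,y_i)$ have shape $(\xi,\eta)$. Let $t_i,t_i'\in\OO$ satisfy $\hat t_i\to\xi\cdot\zeta$ and $\hat t_i'\to\eta\cdot\zeta$. Suppose that for each $p\notin S$ there is a primitive $z_{i,p}\in L_p$ with
$$q(z_{i,p})=D_i,\qquad x_i\cdot z_{i,p}=t_i,\qquad y_i\cdot z_{i,p}=t_i'.$$
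Then for large $i$ there is $z_i\in\Lambda a_i$ with $(x_i,y_i,z_i)\in K_p(x_i,y_i,z_{i,p})$ for every $p\notin S$. Moreover $(x_i,z_i)$ and $(y_i,z_i)$ have shapes $(\xi,\zeta)$ and $(\eta,\zeta)$.}

\pf For $p\in S$, Lemma 3.1.1(a) provides solutions $z_{i,p}$ of the same equations with $\kappa_iz_{i,p}\to\zeta_p$. For large $i$ we have $z_{i,p}\in K_pa_i$ at every prime. This follows from Lemma 3.1.1(b) if $p\in S$, and from Lemma 3.2.1 otherwise. At the real places the prescribed Gram matrix, divided by $D_i$, converges to that of $(\xi,\eta,\zeta)$. So Lemma 3.3.2 applies and produces $z_i$, which lies in $\Lambda a_i$ by Lemma 3.3.1.\eop

\subsection{Proof of Theorem 4.4.1}

Before proving Theorem 5.1.1, we derive its consequence for finite covers.

\stmt{Theorem 4.4.1}{Let $M$ be arithmetic of simplest type, of dimension at least $4$. Let $M'\to M$ be a finite cover, and let $M''\to M$ be the largest congruence cover through which it factors. All but finitely many hypersurfaces have the same number of elevations to $M'$ as to $M''$. If $M'\neq M''$, then only finitely many hypersurfaces lift to $M'$.}

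\pf Let $A'\subset A''\subset\Gamma$ be the groups of the covers. Apply Theorem 5.1.1 to the normal core $N$ of $A'$. Since the conclusion holds for every conjugate of $\pi_1(Y)$, we may replace $\Gamma^*$ by its normal closure. Then $A'\Gamma^*$ is a congruence subgroup containing $A'$, so it contains $A''$. For $Y$ outside the finite exceptional set and $\gamma\in\Gamma$,
$$A''\subset A'\Gamma^*\subset A'N\gamma\pi_1(Y)\gamma^{-1}=A'\gamma\pi_1(Y)\gamma^{-1}.$$
Thus $A'\gamma\pi_1(Y)=A''\gamma\pi_1(Y)$, and these double cosets index the elevations. If such a $Y$ lifts to $M'$, then $\gamma\pi_1(Y)\gamma^{-1}\subset A'$ for some $\gamma$, and the display gives $A''=A'$.\eop

\section{Normal subgroups and hyperplanes}

\subsection{The Lefschetz theorem}

\stmt{Theorem 5.1.1}{Let $M=\mathbb H^n/\Gamma$ be arithmetic of simplest type, with $n\ge4$, and let $N$ be a nontrivial normal subgroup of $\Gamma$. There is a congruence subgroup $\Gamma^*\subset\Gamma$ such that $\Gamma^*\subset N\cdot\pi_1(Y)$ for all but finitely many hypersurfaces $Y$, and for every choice of $\pi_1(Y)$ in its conjugacy class.}

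\pf It is enough to prove the following.

\medskip
$(*)$ {\em If $N$ is a nontrivial normal subgroup of $\Lambda$, there is an ideal $I\subset I_0$ such that $\Gamma(I)\subset N\Lambda_a$ for all totally positive lines $ka$ outside finitely many $\Lambda$-orbits.}
\medskip

To see this, let $\Gamma$ and $N$ be as in the theorem. Choose $\Lambda'\subset\Gamma\cap\Lambda$ normal of finite index in $\Lambda$. The $\Lambda$-conjugates of $N\cap\Lambda'$ are finitely many nontrivial normal subgroups of $\Lambda'$. Any two nontrivial normal subgroups of $\Lambda'$ are Zariski dense, so they do not commute, and hence they intersect nontrivially. Thus $N$ contains a nontrivial normal subgroup $N_0$ of $\Lambda$, to which we apply $(*)$. If $\gamma\in\Gamma\cap\Gamma(I)$ is written as $\nu h$ with $\nu\in N_0$ and $h\in\Lambda_a$, then $h\in\Gamma$. The exceptional lines lie in finitely many $\Gamma$-orbits, so $\Gamma^*=\Gamma\cap\Gamma(I)$ works.

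Suppose that $(*)$ fails. Then there are distinct hypersurfaces, represented by vectors $a_i$, with $\Gamma(i!\,I_0)\not\subset N\Lambda_{a_i}$. This property is unaffected by scaling $a_i$ or translating it by $\Lambda$, so we may assume the conclusions of Lemma 4.2.1. We will find a single $\Gamma(I)$ contained in $N\Lambda_{a_i}$ for all large $i$ in a subsequence, which is a contradiction.

Say that $x,y\in\Lambda a$ are {\em related} if $y\in Nx$. This is a $\Lambda$-invariant equivalence relation, and $a$ is related to $\gamma a$ exactly when $\gamma\in N\Lambda_a$. If two pairs of a triple are related, so is the third. We use this three times, obtaining first one regular related pair, then many related pairs, and then all the pairs we need.

\medskip\noindent
{\bf Claim 1: } {\em After passing to a subsequence, there is a sequence of related pairs which has an admissible shape and is regular at every $p\notin S$.}
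\medskip

Put $\m_j=\m(a,g_ja)$. Let $\g_j$ be the product of the primes outside $S$ that divide both $D$ and $a\cdot g_ja$. If $p\mid\m_j$, then $a$ is an eigenvector of $g_j$ modulo $p$. So Lemma 4.1.2(3) gives
\begin{equation}\label{eq:uni}
p\mid\m_j,\ l\ne j\quad\Longrightarrow\quad(a,g_la)\mbox{ is unimodular at }p.
\end{equation}
In particular the $\m_j$ are pairwise coprime. Each divides $F(a)$, which is nonzero for large $i$ and has norm $\ll(\Nm D)^{m/2}$. By Lemma 4.1.2(4), a prime divides at most $n-1$ of the $\g_j$. Therefore
$$\prod_{j=1}^r\Nm(\m_j\g_j)\ll(\Nm D)^{m/2+n}=(\Nm D)^{r/4}.$$
The two smallest factors have product $\ll(\Nm D)^{1/2}$. Passing to a subsequence and renumbering, we assume that they are the first two.

Write $t_j=a\cdot g_ja$ and $g_ja\equiv\lambda_ja\pmod{\m_j}$. Let $\g$ be the greatest common divisor of $\g_1$ and $\g_2$. By (\ref{eq:uni}), the ideals $\m_1,\m_2,\g$ are pairwise coprime. For $p\mid\g$, Lemma 3.2.3 applied to $(a,g_1a)$ and $(a,g_2a)$ therefore gives a unit $s_p$.

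The pairs $(\alpha,g_j\alpha)$ are admissible by Lemma 4.2.1. Choose an admissible triple $(\alpha,g_1\alpha,\zeta)$ with $(\alpha,\zeta)\in\GG(\alpha,g_2\alpha)$. By Lemma 4.2.2 there is $b=b_i\in\OO$ with $\hat b\to g_1\alpha\cdot\zeta$ and
$$b\equiv\lambda_1t_2\ \ (\mathrm{mod}\ \m_1),\qquad b\equiv\lambda_2t_1\ \ (\mathrm{mod}\ \m_2),\qquad b\equiv s_p\ \ (\mathrm{mod}\ p)\mbox{ for }p\mid\g,$$
such that $\Delta(b)$ is coprime to $D\Delta(t_1)$. At primes dividing $\m_1\m_2$ this last property follows from (\ref{eq:det}) and (\ref{eq:uni}). At primes dividing $\g$ it holds because $s_p$ is a unit.

For each $p\notin S$ we now find $z_p$ such that
$$(a,z_p)\in K_p(a,g_2a),\qquad g_1a\cdot z_p=b,\qquad (g_1a,z_p)\mbox{ is independent at }p.$$

\begin{itemize}
\item If $(a,g_2a)$ is regular at $p$, apply Lemma 3.2.2 to the pair $(a,g_1a)$ and the numbers $t_2,b$. Lemma 3.2.1 then gives the first property.
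\item If $(a,g_1a)$ is regular at $p$, apply Lemma 3.2.2 to $(a,g_2a)$ and the numbers $t_1,b$, obtaining a vector $x$. By Lemma 3.2.1, some $\kappa\in K_p$ takes $(a,x)$ to $(a,g_1a)$. Put $z_p=\kappa g_2a$.
\item If neither pair is regular, then both are independent at $p$ by (\ref{eq:uni}), so $p\mid\g$. Lemma 3.2.3 gives $z_p$, and $(g_1a,z_p)$ is unimodular.
\end{itemize}

Lemma 4.3.3 turns these local solutions into a vector $z\in\Lambda a$. By Lemma 4.3.2, the pair $(a,z)$ is $\Lambda$-equivalent to $(a,g_2a)$, so it is related. Hence $(g_1a,z)$ is related. It has the admissible shape $\sigma=(g_1\alpha,\zeta)$ and inner product $b$. It is regular outside $S$, since $b$ is coprime to $D$. This proves Claim 1.

\medskip\noindent
{\bf Claim 2: } {\em There is a nonempty, open, $\GG$-invariant set $W$ of admissible pairs with the following property. Let $(x_i,y_i)$ have shape in $W$ and be independent at every $p\notin S$, and let $\Delta(x_i\cdot y_i)$ be coprime to $\Delta(b_i)$. Then $x_i$ and $y_i$ are related for large $i$.}
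\medskip

Let $W$ be the set of pairs $(\xi,\eta)$ which extend to an admissible triple $(\xi,\eta,\zeta')$ with both $(\xi,\zeta')$ and $(\eta,\zeta')$ in $\GG\sigma$. It is nonempty by Lemma 4.3.1 and open by Lemma 3.1.1.

Given $(x,y)$ as in the claim, Lemma 3.2.2 applies at every $p\notin S$, with $e=0$ and $t=t'=b$. Lemma 4.3.3 then gives $z\in\Lambda a$ such that $(x,z)$ and $(y,z)$ have shape $\sigma$ and inner product $b$, and are regular outside $S$. By Lemmas 3.2.1 and 4.3.2, both are $\Lambda$-equivalent to the pair of Claim 1. So $x$ and $y$ are both related to $z$.

\medskip\noindent
{\bf Claim 3: } {\em There is a nonempty, open, $\GG$-invariant set $W'\subset\XX^2$ such that, if $\gamma,\delta\in\Lambda$ and $(\delta\alpha,\gamma\alpha)\in W'$, then $\delta a_i$ and $\gamma a_i$ are related for large $i$.}
\medskip

Let $W'$ be the set of pairs $(\xi,\eta)$ which extend to an admissible triple $(\xi,\eta,\zeta')$ with both $(\xi,\zeta')$ and $(\eta,\zeta')$ in $W$. It is open, and it is nonempty by Lemma 4.3.1. By invariance we may assume that $\delta=1$, and then $\gamma\ne1$. Fix such a $\zeta'$ for $(\alpha,\gamma\alpha)$.

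Put $s=a\cdot\gamma a$ and $\m=\m(a,\gamma a)$, and write $\gamma a=\lambda a+u$ with $u\in\m L$. Then
$$a\wedge\gamma a\wedge\gamma^2a=a\wedge u\wedge\gamma u$$
is divisible by $\m^2$. For large $i$ it is nonzero, by Lemma 4.2.1(4), and at each real place its size is $\ll D^{3/2}$. Hence $\Nm\,\m\ll(\Nm D)^{3/4}$.

Use Lemma 4.2.2 twice. First choose $t$ with $\hat t\to\alpha\cdot\zeta'$ and with $\Delta(t)$ coprime to $\Delta(s)\Delta(b)$. Then choose $t'\equiv\lambda t\pmod\m$ with $\hat t'\to\gamma\alpha\cdot\zeta'$ and with $\Delta(t')$ coprime to $\Delta(b)$. At the primes dividing $\m$ the last condition follows from (\ref{eq:det}), since these primes divide $\Delta(s)$.

Lemmas 3.2.2 and 4.3.3 now give $z\in\Lambda a$ with $a\cdot z=t$ and $\gamma a\cdot z=t'$, such that both $(a,z)$ and $(\gamma a,z)$ satisfy the hypotheses of Claim 2. So $a$ and $\gamma a$ are related, which proves Claim 3.

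\medskip
To finish, consider the subgroup
$$\Lambda_\infty=\{\gamma\in\Lambda\mid\gamma\in N\Lambda_{a_i}\mbox{ for all large }i\}.$$
Let $\xi\in\XX$. Since $\GG$ is transitive on $\XX$ and $\Lambda\alpha$ is dense, there is $\delta\in\Lambda$ with $(\delta\alpha,\xi)\in W'$. The set of $\eta$ with $(\delta\alpha,\eta)\in W'$ is an open neighborhood of $\xi$. By Claim 3, every $\gamma$ for which $\gamma\alpha$ lies in this neighborhood belongs to the coset $\delta\Lambda_\infty$. Two such neighborhoods that overlap contain a common point of $\Lambda\alpha$, so they determine the same coset. We obtain a locally constant map
$$c:\XX\to\Lambda/\Lambda_\infty\qquad\mbox{with}\qquad c(\gamma\alpha)=\gamma\Lambda_\infty .$$

The space $\XX$ is the product of a connected real manifold with a $K_S$-orbit. So $c(\gamma\alpha)=c(\alpha)$ whenever $\gamma\alpha$ is close enough to $\alpha$ at the primes of $S$. This holds for all $\gamma\in\Gamma(I)$, if $I\subset I_0$ is divisible by high powers of those primes. Thus $\Gamma(I)\subset\Lambda_\infty$. Since $\Gamma(I)$ is finitely generated, it lies in $N\Lambda_{a_i}$ for all large $i$. This is the required contradiction.\eop

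\subsection{Related results}

Taking $N$ to be the commutator subgroup gives a Lefschetz theorem for homology which includes torsion.

\stmt{Theorem 5.2.1}{Let $M$ be as in Theorem 5.1.1. For all but finitely many hypersurfaces $Y$, the cokernel of $H_1(Y,\mathbb Z)\to H_1(M,\mathbb Z)$ is a quotient of one fixed finite congruence quotient of $\Gamma$. For these $Y$ and any abelian group $A$, every class in $H^1(M,A)=\mathrm{Hom}(\Gamma,A)$ which vanishes on $Y$ has a congruence subgroup as its kernel.}

\pf The cokernel is $\Gamma/[\Gamma,\Gamma]\pi_1(Y)$, which is a quotient of $\Gamma/[\Gamma,\Gamma]\Gamma^*$.\eop

The two qualifications in Theorem 5.1.1 are necessary. Exceptional hypersurfaces occur: by \cite{Mi}, some finite cover of $M$ contains an embedded two-sided nonseparating hypersurface, and its fundamental group lies in the kernel of the dual map onto $\mathbb Z$. Nor can $\Gamma^*$ be replaced by $\Gamma$. For a good prime $p$, the group $\Lambda$ acts irreducibly on $L/pL$, while every hypersurface subgroup preserves a line there.

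The theorem is false for $n=2$, where hypersurface subgroups are cyclic. We have not settled the case $n=3$. There the stabilizer of two crossing planes is a torus, and a class group prevents the use of Lemma 3.3.1.

\end{document}
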